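\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}

\begin{document}
\title{Near-optimal quantum security bounds\\ for Feistel shuffles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A Feistel shuffle acts on $N=k^r$ cards whose positions are strings of $r$
digits in base $k$. Each round shifts one digit by a random function of the
other $r-1$. The case $k=2$ is the Thorp shuffle, and the case $r=2$ is the
Luby--Rackoff cipher. Let $K=k^{r-1}$. We show that for every $\eps>0$, after
$O_\eps(r)$ rounds the law of the whole deck is within total variation distance
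$1/N$ of a law that is exactly $K^{1-\eps}$-wise uniform. Hence the cipher
withstands $K^{1-\eps}/2$ quantum queries to itself and its inverse. The
exponent cannot be raised above $1$. For the Luby--Rackoff cipher with a bounded
number of rounds, the earlier quantum bounds known to us do not go beyond
$K^{1/2}$.
\end{abstract}

\section{Introduction}

If the path of one card through a shuffle can be followed without looking at the
others, then the shuffle is also a cipher: the starting position of a card is
the plaintext and its final position is the ciphertext. Morris \cite{morris}
gives this as a reason for studying the Thorp shuffle, which is the extreme
member of the family of Feistel ciphers. A mixing bound for the whole deck is
the ideal guarantee. It protects against every attacker, including one who makes
queries in quantum superposition. Most Feistel shuffles, however, use far too
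little randomness to mix the whole deck in a few passes, and the known bounds
for part of the deck do not cover such an attacker.

In this paper we prove a substitute that holds for the entire family. Suppose
the round functions have $K$ possible inputs. After a number of passes that
depends only on $\eps$, the law of the whole deck is close to one under which
any $K^{1-\eps}$ cards are \emph{exactly} uniform (Theorem~\ref{main}). This
gives quantum security with a nearly optimal exponent
(Corollary~\ref{quantum}).

\section{Previous work}

Thorp's shuffle dates from 1973 \cite{thorp}. For $N$ a power of two, Morris
bounded its mixing time by $O(\log^4N)$ \cite{imp} and then by $O(\log^3N)$
\cite{morris}, using entropy and collisions between pairs of cards. Recent
preprints give $O(\log^{5/3}N)$ \cite{jiang} and the optimal order $O(\log N)$
\cite{openai}. For $k=2$ our theorem follows from the last of these. When $k$ is
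large, a bounded number of passes cannot mix the deck, so no argument of that
kind is available.

Security against classical queries is well understood. Luby and Rackoff
\cite{lr} showed that for $r=2$, four rounds withstand $o(K^{1/2})$ queries.
Maurer and Pietrzak \cite{mp} reached $K^{1-\eps}$ queries with $O(1/\eps)$
rounds, and Patarin \cite{patarin} reached $o(K)$. Morris, Rogaway and Stegers
\cite{mrs} obtained $K^{1-\eps}$ for the Thorp shuffle, and Hoang and Rogaway
\cite{hr} extended their method to the other Feistel shapes.

These proofs examine a transcript of queries and answers, which a quantum
attacker does not produce. The difference is real: for $r=2$, three rounds fall
to forward quantum queries \cite{km} and four rounds fall to two-sided ones
\cite{ito}. Zhandry \cite{zhandry} therefore built quantum-secure permutations
from shuffles that mix the whole deck. Hosoyamada and Iwata \cite{hi} gave an
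argument for four rounds and forward queries, in which a gap was later found
\cite{bcej}. The result closest to ours is due to Carolan \cite{carolan}. He
proved that for $r=2$, seven rounds withstand two-sided quantum queries, up to a
small power of $K$ in number. We know of no earlier quantum bound beyond
$K^{1/2}$ for a bounded number of rounds.

Several of our tools have precedents. Exposing the cards one at a time is as in
\cite{mrs,hr}. Deriving high independence from an expansion property goes back
to Siegel \cite{siegel}; see also Thorup \cite{thorup}. Our proof of expansion
uses containers in the spirit of Kleitman and Winston \cite{kw}, and random
witnesses in the spirit of Impagliazzo and Kabanets \cite{ik}. The cancellation
produced by an isolated card resembles one used by Cassidy \cite{cassidy}. The
passage from approximate to exact uniformity follows \cite{agm,al}.

\section{Background}

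Let $\Omega$ be a set of $N\ge2$ positions, let $\Sym$ be its symmetric group,
and let $\U$ be the uniform law on $\Sym$. For a signed measure $\mu$ on $\Sym$
put $\|\mu\|=\sum_\pi|\mu(\pi)|$. Powers of measures are convolution powers.

A function on $\Sym$ has \emph{degree at most $q$} if it is a linear combination
of indicators of events $\{\pi(x_1)=y_1,\dots,\pi(x_q)=y_q\}$. A probability
measure is \emph{$q$-wise uniform} if it gives every such function the same mean
as $\U$ does. The link with quantum algorithms is the polynomial method of
\cite{bbcmw}.

\begin{proposition}\label{poly}
If a quantum algorithm makes at most $q$ queries to $\pi$ and $\pi^{-1}$, then
its acceptance probability has degree at most $2q$ as a function of $\pi$.
\end{proposition}

\begin{proof}
Every entry of a query matrix, for $\pi$ or for $\pi^{-1}$, has degree at most
$1$. So the final amplitudes have degree at most $q$, and their squared moduli
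have degree at most $2q$.
\end{proof}

Let $V_m$ be the space of functions on $m$-tuples of distinct positions. We
extend such functions by zero to $\Omega^m$. Call $g\in V_m$ \emph{harmonic} if
summing $g$ over any one coordinate, with the others fixed, gives zero. The
harmonic functions form an $\Sym$-invariant subspace. A measure $\mu$ acts on
$V_m$ by
\[
(\mu g)(x)=\sum_\pi\mu(\pi)\,g(\pi x).
\]

Let $\Lambda_m$ be the set of irreducible representations of $\Sym$ that occur
in $V_m$ but not in $V_{m-1}$, where $V_0$ is trivial. Ignoring a coordinate
embeds $V_{m-1}$ in $V_m$, and a function is harmonic exactly when it is
orthogonal to the $m$ images so obtained. Hence every copy in $V_m$ of a
representation $\rho\in\Lambda_m$ consists of harmonic functions.

Write $\hat\mu(\rho)=\sum_\pi\mu(\pi)\rho(\pi)$. The functions of degree at most
$q$ are spanned by the matrix coefficients of $V_q$. So a signed measure $\mu$
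of total mass $1$ agrees with $\U$ on these functions if and only if
\begin{equation}\label{fourier}
\hat\mu(\rho)=0\qquad\text{for all }\rho\in\Lambda_1\cup\dots\cup\Lambda_q.
\end{equation}

\begin{proposition}\label{correct}
Let $\mu$ be a nonnegative measure with $\|\mu\|\le1$. Suppose that
$\|\mu g\|_\infty\le N^{-4m}\|g\|_\infty$ for all $1\le m\le q$ and all harmonic
$g\in V_m$. Then there is a $q$-wise uniform law $\nu$ with
\[
\|\mu-\nu\|\le 1-\|\mu\|+6N^{-3/2}.
\]
\end{proposition}

\begin{proof}
We have $\dim V_m\le N^m$. So for $\rho\in\Lambda_m$ the $\ell^2$ operator norm
of $\hat\mu(\rho)$ is at most $N^{m/2}N^{-4m}$, and the dimensions $d_\rho$
satisfy $\sum_{\rho\in\Lambda_m}d_\rho^2\le N^{2m}$. Define the real signed
measure
\[
\phi(\pi)=\frac1{N!}\sum_{m=1}^q\ \sum_{\rho\in\Lambda_m}
d_\rho\,\mathrm{tr}\bigl(\hat\mu(\rho)\rho(\pi)^{-1}\bigr).
\]
It has total mass zero, and $|\phi|\le\gamma\,\U$ with $\gamma=2N^{-3/2}$. Thus
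$\nu_0=\mu-\phi+\gamma\,\U$ is nonnegative and has mass $\|\mu\|+\gamma$. By
Fourier inversion it satisfies (\ref{fourier}). Let $\nu$ be $\nu_0$ normalized
to mass $1$. Then $\|\mu-\nu_0\|\le2\gamma$ and
$\|\nu_0-\nu\|\le1-\|\mu\|+\gamma$.
\end{proof}

\section{Feistel shuffle}

Let $G$ be an abelian group of order $k\ge2$ and let $r\ge2$. Put
\[
\Omega=G^r,\qquad N=k^r,\qquad K=k^{r-1},
\]
so that $N\le K^2$ and $r\le1+\log_2K$. Let $F_1,F_2,\dots$ be independent
uniformly random functions from $G^{r-1}$ to $G$. In round $l$, take
$i\in\{1,\dots,r\}$ with $i\equiv l \pmod r$. The card at position $z$ moves by
the rule
\[
z_i\ \longrightarrow\ z_i+F_l(z_{-i}),
\]
where $z_{-i}$ lists the other coordinates. A \emph{pass} is an interval of $r$
rounds, and $X_t$ is the permutation produced by the first $t$ rounds. Up to a
rotation of the coordinates, $k=2$ gives the reverse Thorp shuffle of
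\cite{morris}, and $r=2$ gives the Luby--Rackoff cipher.

Our main estimate says that, once a rare event is discarded, a bounded number of
passes contracts harmonic functions at a rate proportional to the number of
cards involved.

\begin{lemma}\label{mainlemma}
Let $0<\eps\le\frac12$. There are constants $L=(1/\eps)^{O(1/\eps)}$,
$c=\Omega(\eps^3)$ and $K_0$, depending only on $\eps$, such that the following
holds whenever $K\ge K_0$. There is an event $\G$ with $\PP(\G)\ge1-N^{-3}$ for
which the measure $\mu(\pi)=\PP(\G,\ X_{(L+1)r}=\pi)$ satisfies
\[
\|\mu g\|_\infty\le K^{-cm}\|g\|_\infty
\]
for all $1\le m\le K^{1-\eps}$ and all harmonic $g\in V_m$.
\end{lemma}

We postpone the proof and first draw the consequences.

\begin{theorem}\label{main}
Let $0<\eps\le\frac12$. There are an integer $C=(1/\eps)^{O(1/\eps)}$ and a
constant $K_1$, depending only on $\eps$, with the following property. If
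$K\ge K_1$ and $t\ge Cr$, then there is a $\lfloor K^{1-\eps}\rfloor$-wise
uniform law $\nu$ such that the law $P_t$ of $X_t$ satisfies
\[
\|P_t-\nu\|\le 1/N.
\]
\end{theorem}

\begin{proof}
Let $J=\lceil8/c\rceil$ and $C=J(L+1)$. Then $\mu^J\le P_{Cr}$, and
$\|P_{Cr}-\mu^J\|=1-\|\mu^J\|\le JN^{-3}$. The operator $\mu$ preserves
harmonicity, so Lemma~\ref{mainlemma} gives
\[
\|\mu^Jg\|_\infty\le K^{-8m}\|g\|_\infty\le N^{-4m}\|g\|_\infty
\]
for harmonic $g\in V_m$ with $1\le m\le K^{1-\eps}$.
Proposition~\ref{correct} now provides $\nu$ with
$\|P_{Cr}-\nu\|\le2JN^{-3}+6N^{-3/2}$, which is at most $1/N$ for large $K$.
Further rounds preserve $q$-wise uniformity and do not increase the distance.
\end{proof}

\begin{corollary}\label{quantum}
Let $K\ge K_1$, let $s\ge1$ be an integer and let $t\ge sCr$. A quantum
algorithm that makes at most $K^{1-\eps}/2$ queries to a permutation and its
inverse distinguishes $X_t$ from a uniform permutation with advantage at most
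$N^{-s}$.
\end{corollary}

\begin{proof}
Write $P_t$ as a convolution of $s$ laws, each covering at least $C$ passes. By
Theorem~\ref{main} the $j$th of them is $\nu_j+\Delta_j$, where $\nu_j$ is
$\lfloor K^{1-\eps}\rfloor$-wise uniform and $\|\Delta_j\|\le1/N$. Let $\Delta$
be the convolution of the $\Delta_j$. Then $P_t-\Delta$ has mass $1$ and
satisfies (\ref{fourier}), since each term in its expansion contains some
$\nu_j$. By Proposition~\ref{poly}, the advantage is at most
$\|\Delta\|\le N^{-s}$.
\end{proof}

The exponent in the corollary cannot exceed $1$. Indeed, $t$ rounds have at most
$k^{tK}=N^{tK/r}$ outcomes, so $\lceil4tK/r\rceil$ classical queries distinguish
$X_t$ from uniform whenever that number is at most $N/2$. In the theorem, even
the loss of $\eps$ is unavoidable.

\begin{proposition}\label{sharp}
Let $t\ge2$, $k\ge8t$ and $u=\lceil K(4t/k)^{1/(t-1)}\rceil$. Every $4tu$-wise
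uniform law gives mass at most $1/N$ to the support of $P_t$.
\end{proposition}

\begin{proof}
Put $q=4tu$, and note that $u\le K$ and $q\le N/2$. Fix $F_1,\dots,F_t$. For
each round, independently choose $u$ of the $K$ arguments at random. The
expected number of cards that use only chosen arguments is $N(u/K)^t\ge q$. So
some $u$ values of each $F_l$ determine the images of at least $q$ cards. There
are at most $(Kk)^{tu}=N^{tu}$ such tables of values. Hence every permutation in
the support extends one of at most $N^{tu}$ partial maps of size $q$. A $q$-wise
uniform permutation extends a given one with probability at most
$(N/2)^{-q}\le N^{-2tu}$.
\end{proof}

For $r=2$ we have $4tu=O_t(K^{1-1/(t-1)})$, so Theorem~\ref{main} requires at
least $1/\eps$ rounds.

\bigskip
We turn to Lemma~\ref{mainlemma}. In outline, a card that goes through a pass
without meeting the other tracked cards makes the mean of a harmonic function
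vanish. We must therefore show that it is very unlikely for all of them to have
meetings. This is false without conditioning, since cards that meet share their
randomness and a large set can keep meeting at small cost. The event $\G$ rules
out such sets.

From now on $\eps$ is fixed, $K$ is large in terms of $\eps$, and
\[
M=K^{1-\eps},\qquad \beta=\eps(r-1)/4 .
\]
The \emph{line} of a card in round $l$ is the argument at which it evaluates
$F_l$. Two cards \emph{meet} in round $l$ if they have the same line. A set $W$
of cards \emph{blocks} the card $a$ in round $l$ if some member of $W$ has the
same line as $a$. In particular, $W$ always blocks its own members.

A \emph{window} is an interval of $r-1$ rounds. It is \emph{clear} for $a$ and
$W$ if $W$ blocks $a$ in at most $\beta$ of its rounds. For an interval $I$ of
at least $r$ rounds, define the set of cards \emph{trapped} by $W$ to be
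\[
T_I(W)=\{a:\ \text{no window contained in $I$ is clear for $a$ and $W$}\}.
\]
Note that $W\subseteq T_I(W)$ and $T_I(\emptyset)=\emptyset$.

Given pairs of cards $(a_1,b_1),\dots,(a_w,b_w)$, let $\Gamma_i$ be the set of
cards in the first $i$ pairs. The sequence is a \emph{chain in $I$} if for every
$i$ there is a round $l\in I$ such that
\begin{itemize}
\item $a_i$ meets $b_i$ in round $l$, and
\item the window just before $l$ lies in $I$ and is clear for $a_i$ and
$\Gamma_{i-1}\cup\{b_i\}$.
\end{itemize}
The second condition forces $a_i\notin\Gamma_{i-1}\cup\{b_i\}$.

We will also use \emph{modified shuffles}. In these, certain cards chosen in
advance each use their own independent copy of $F_l$ during certain rounds. Two
cards may then share a position. The definitions above are unchanged.

\begin{lemma}\label{unlikely}
Let $I$ be an interval of $\ell$ rounds of a possibly modified shuffle.
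Conditionally on the functions of earlier rounds, a fixed sequence of $w$ pairs
is a chain in $I$ with probability at most $(\ell K^{-1+\eps/4})^w$.
\end{lemma}

\begin{proof}
Condition on the paths through $I$ of the cards in $W=\Gamma_{i-1}\cup\{b_i\}$.
This decides the requirements for the first $i-1$ pairs. It reveals function
values only at the lines of these cards, and the other values remain independent
and uniform. We may assume $a_i\notin W$. Fix $l$, and condition also on the
path of $a_i$ up to the start of the window before $l$.

The line of $a_i$ in round $l$ consists of the $r-1$ coordinates written during
that window. So there is just one path through the window that makes $a_i$ meet
$b_i$ in round $l$. If the window is clear along this path, then following it
prescribes at least $r-1-\beta$ unrevealed function values. This has probability
at most $k^{-(r-1-\beta)}=K^{-1+\eps/4}$. Sum over $l$ and multiply over $i$.
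\end{proof}

\begin{lemma}\label{extend}
Let $I$ be an interval of at least $r$ rounds and let $Q$ be the next pass.
Suppose the shuffle is modified, if at all, only during $Q$. Consider a chain in
$I\cup Q$ with set of cards $\Gamma$, and a card $a\notin T_I(\Gamma)$. Then at
least one of the following holds.
\begin{enumerate}
\item[(i)] For some $b\in\Gamma$, the pair $(a,b)$ extends the chain.
\item[(ii)] For every $b\ne a$ that meets $a$ during $Q$, the pair $(a,b)$
extends the chain.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a window in $I$ that is clear for $a$ and $\Gamma$, and let $s$ be its last
round. Suppose first that $\Gamma$ blocks $a$ in some round of $I\cup Q$ after
$s$, and let $l$ be the first such round. The blocked rounds of the window
before $l$ all lie in the original clear window. So the window before $l$ is
clear, and (i) holds.

Otherwise, every window that ends at or after $s$ and lies in $I\cup Q$ is clear
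for $a$ and $\Gamma$. Let $b\ne a$ meet $a$ during $Q$, for the first time in
round $l$. It suffices to show that they do not meet in the window before $l$.
Such a meeting would occur in a round $l'\in I$. The two cards would then be at
distinct positions on one line, so after round $l'$ they would differ in the
coordinate just written. That coordinate is unchanged, and is part of the line,
throughout rounds $l'+1,\dots,l'+r-1$. This contradicts the meeting in round
$l$.
\end{proof}

Run backwards, a Feistel shuffle is again a Feistel shuffle, with the same lines
and the same trapped sets. Both lemmas therefore have time-reversed versions.

We now fix the constants. Put
\[
H=\lceil45/\eps\rceil,\qquad A=2H+1,\qquad D=32(A+1)/\eps,\qquad
n=\lceil16/\eps\rceil .
\]
A \emph{segment of level $0$} is a pass. A \emph{segment of level $i+1$} is an
interval divided as
\begin{equation}\label{segment}
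Q_0\,I_1\,Q_1\,I_2\cdots Q_{A-1}\,I_A\,Q_A ,
\end{equation}
where the $Q_j$ are passes and the $I_j$ are segments of level $i$. Let $L$ be
the number of passes in a segment of level $n$. Then
$L\le(2A+1)^n=(1/\eps)^{O(1/\eps)}$. The next lemma is the expansion property
that defines $\G$.

\begin{lemma}\label{notraps}
Let $I^*$ consist of the first $L$ passes. With probability at least $1-N^{-3}$,
every set $R$ of cards with $1\le|R|\le M$ satisfies $|T_{I^*}(R)|<D|R|$.
\end{lemma}

\begin{proof}
We show that, outside a rare event, a large trapped set on one segment yields a
polynomially larger trapped set on a segment of the next lower level. Put
\[
\eta=\frac1{4\log_2K},\qquad \zeta=\frac{\eta\,K^{-\eps/4}}{2D}.
\]

\medskip\noindent
\emph{Step 1: the rare event.}
Take a segment $I$ of positive level in the recursive division of $I^*$, written
as in (\ref{segment}). Take an index $j\le H+1$, and name the cards by their
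positions at the start of $I_j$. Let $W$ be a set with $1\le|W|\le M$, and put
\[
Y=T_{I_j}(W),\qquad w=\lceil|W|/4\rceil .
\]
The set $Y$ depends only on $W$ and the functions in $I_j$. Give each sequence
of $w$ pairs of cards from $Y$ the weight
\[
\prod_{i=1}^w\frac1{|Y|}
\Bigl(\mathbf 1\{b_i\in\Gamma_{i-1}\}+\frac M{|Y|}\Bigr).
\]
Since $|\Gamma_{i-1}|\le2(w-1)<|W|/2\le M$, the total weight of all sequences is
at most $(2M)^w$. For $j<j'\le j+H$, let $Z_{j'}$ be the total weight of those
that are chains in $I_{j'}\cup Q_{j'}$. Call $(I,j,W)$ \emph{forward
exceptional} if $Z_{j'}\ge\zeta^w$ for all $H$ of these $j'$.

Put $\ell=Lr$, which is $O_\eps(\log K)$. Condition on the functions before
$I_{j'}$. By Lemma~\ref{unlikely} and Markov's inequality, the event
$Z_{j'}\ge\zeta^w$ has conditional probability at most
\[
\bigl(2M\ell K^{-1+\eps/4}/\zeta\bigr)^w
=\bigl(4D\ell\,\eta^{-1}K^{-\eps/2}\bigr)^w\le K^{-\eps w/3}.
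\]
The intervals $I_{j'}\cup Q_{j'}$ are disjoint. So $(I,j,W)$ is forward
exceptional with probability at most $K^{-\eps Hw/3}\le K^{-15w}$.

For $j\ge H+1$, define \emph{backward exceptional} in the same way, using
time-reversed chains in $Q_{j'-1}\cup I_{j'}$ for $j-H\le j'<j$. The same bound
holds.

A given $w$ arises from at most $4N^{4w}\le4K^{8w}$ sets $W$. The number of
choices of $I$, $j$ and the direction depends only on $\eps$. Hence an
exceptional triple exists with probability
$O_\eps(K^{-7})\le K^{-6}\le N^{-3}$. For the rest of the proof, assume there is
none.

\medskip\noindent
\emph{Step 2: a larger trapped set.}
Let $I$ be a segment of positive level as above. Suppose that $1\le|R|\le M$ and
that $S=T_I(R)$ has $|S|\ge D|R|$. We claim that there are $j$ and $W$ with
\begin{equation}\label{grow}
1\le|W|\le|R|\qquad\text{and}\qquad|T_{I_j}(W)|>K^{\eps/8}|S|.
\end{equation}

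Mark each pair (round, line) used by a card of $R$ during $Q_0,\dots,Q_A$. There
are at most $(A+1)r|R|$ marks. Each card of $S$ uses more than
$\beta\ge\eps r/8$ marks in each of these passes, since a pass contains a
window. Put $\tau=|S|/(D|R|)\ge1$. We will maintain a shrinking set
$S'\subseteq S$. Call a mark \emph{light} if at most $\tau$ cards of the current
$S'$ use it. To \emph{prune} $S'$ is to delete cards one at a time, for as long
as possible, where a card may be deleted if in some $Q_i$ all the marks it uses
are light.

Start with $W=R$, $j=1$ and $S'=S$, and prune. Then repeat the following move
for as long as possible. If there are an index $j'$ and a set $W'$ with
\[
|W'|\le|W|/2\qquad\text{and}\qquad|S'\setminus T_{I_{j'}}(W')|\le\eta|S|,
\]
replace $(W,j)$ by $(W',j')$, intersect $S'$ with $T_{I_{j'}}(W')$, and prune.

Charge each pruned card to the light marks it uses. A light mark stays light, so
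it is charged at most $\tau$ times during the whole process. The total number of
pruned cards is therefore at most
\[
\frac{(A+1)r|R|\,\tau}{\eps r/8}=\frac{|S|}4 .
\]
As long as $W$ is nonempty, at most $\log_2K$ moves have been made, and their
intersections have removed at most $|S|/4$ cards. So $|S'|\ge|S|/2>\eta|S|$,
which shows that no move can make $W$ empty. The process thus stops with
$1\le|W|\le|R|$ and with the following properties.
\begin{enumerate}
\item[(a)] $S'\subseteq Y$, where $Y=T_{I_j}(W)$.
\item[(b)] For every $j'$ and every $\Gamma$ with $|\Gamma|\le|W|/2$, more than
$\eta|S|$ cards of $S'$ lie outside $T_{I_{j'}}(\Gamma)$.
\item[(c)] In each $Q_i$, every card of $S'$ meets at least $\tau/2$ other cards
of $S'$.
\end{enumerate}
For (c), note that the card uses a mark shared by more than $\tau\ge1$ cards of
$S'$.

Suppose that $|Y|\le K^{\eps/8}|S|$. Assume $j\le H+1$; the other case is the
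time reversal of this one. Fix $j<j'\le j+H$. Consider a chain in
$I_{j'}\cup Q_{j'}$ made of fewer than $w=\lceil|W|/4\rceil$ pairs from $S'$.
Its set of cards $\Gamma$ has size less than $|W|/2$. By (b), Lemma~\ref{extend}
applies to more than $\eta|S|$ cards $a\in S'$.

For each such $a$, in case (i) there is an extension whose weight factor is at
least $1/|Y|$. In case (ii), by (c), there are at least $\tau/2$ extensions
within $S'$, each with factor at least $M/|Y|^2$. Since $\tau M\ge|S|/D$, the
factors of all extensions within $S'$ add up to at least
\[
\frac{\eta|S|}{|Y|}\,\min\Bigl\{1,\ \frac{|S|}{2D|Y|}\Bigr\}\ \ge\ \zeta .
\]
By induction on the length of the chain, $Z_{j'}\ge\zeta^w$. This holds for each
$j'$, so $(I,j,W)$ is exceptional, contrary to assumption. This proves
(\ref{grow}).

\medskip\noindent
\emph{Step 3: iteration.}
Suppose that $1\le|R|\le M$ and $|T_{I^*}(R)|\ge D|R|$. The pair $(I_j,W)$ in
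(\ref{grow}) again satisfies $1\le|W|\le M$ and $|T_{I_j}(W)|\ge D|W|$. So
Step~2 can be applied $n$ times, once at each positive level. It produces a set
of more than $K^{n\eps/8}\ge K^2\ge N$ cards, which is impossible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mainlemma}]
Let $\G$ be the event of Lemma~\ref{notraps}, and let $Q$ be the pass that
follows $I^*$. Fix $1\le m\le M$, a harmonic $g\in V_m$, and distinct cards
$x=(x_1,\dots,x_m)$, named by their starting positions. For
$B\subseteq\{1,\dots,m\}$, let $\PP_B$ refer to the modified shuffle in which
each $x_a$ with $a\notin B$ uses its own functions during $Q$. Let $y$ and $z$
be the positions of the $m$ cards before and after $Q$, and let $p_B(y,z)$ be
the transition probability.

If $a\notin B$, then $z_a$ is uniform and independent of the other entries of
$z$. Since $g$ is harmonic, $\sum_zp_B(y,z)g(z)=0$ unless $B$ is the full set.
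So for the unmodified shuffle, the mean of $g(z)$ given $y$ equals
\[
\sum_z\tilde p(y,z)g(z),\qquad\text{where}\quad
\tilde p=\sum_B(-1)^{m-|B|}p_B .
\]

A pass writes each coordinate exactly once, so $y_a$ and $z_a$ determine the
path of $x_a$ through $Q$. Call $(y,z)$ \emph{covered} if each of these $m$
paths meets another one. If the path of $x_a$ meets no other, then it prescribes
function values at arguments that no other path uses. In that case
$p_{B\cup\{a\}}(y,z)=p_{B\setminus\{a\}}(y,z)$ for every $B$, and so
$\tilde p(y,z)=0$. As $\G$ depends only on the functions in $I^*$, we obtain
\begin{equation}\label{cover}
|(\mu g)(x)|\le\|g\|_\infty\sum_B\PP_B\bigl(\G,\ (y,z)\text{ is covered}\bigr).
\end{equation}

Fix $B$ and put $w=\lceil m/(4D)\rceil$. Suppose that $\G$ occurs and that
$(y,z)$ is covered. Consider a chain in $I^*\cup Q$ made of fewer than $w$ pairs
from our $m$ cards. Its set of cards $\Gamma$ has size less than $m/(2D)$, so
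$|T_{I^*}(\Gamma)|<m/2$. Each of our cards outside $T_{I^*}(\Gamma)$ meets
another of them during $Q$. By Lemma~\ref{extend}, each therefore gives an
extension of the chain. So our cards form at least $(m/2)^w$ chains of length
$w$.

On the other hand, by Lemma~\ref{unlikely}, the expected number of such chains
is at most $(m^2\ell K^{-1+\eps/4})^w$, where now $\ell=(L+1)r$. Markov's
inequality gives
\[
\PP_B\bigl(\G,\ (y,z)\text{ is covered}\bigr)
\le\bigl(2m\ell K^{-1+\eps/4}\bigr)^w
\le K^{-\eps w/2}\le K^{-\eps m/(8D)} .
\]
The sum in (\ref{cover}) has $2^m$ terms. For large $K$ it is thus at most
$K^{-cm}$, where $c=\eps/(10D)=\Omega(\eps^3)$.
\end{proof}

We have not determined the right dependence on $\eps$. Theorem~\ref{main} uses
$(1/\eps)^{O(1/\eps)}$ passes, far more than practical ciphers do, while
Proposition~\ref{sharp} forces only $1/\eps$ rounds. We also leave open whether,
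for $r=2$, a bounded number of rounds withstands $o(K)$ quantum queries. By
Proposition~\ref{sharp}, that could not be proved through closeness to an
exactly $q$-wise uniform law.

\end{document}
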